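\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Qq}{\mathbf{Q}}
\newcommand{\Zz}{\mathbf{Z}}
\newcommand{\Cc}{\mathbf{C}}
\newcommand{\Ff}{\mathbf{F}}
\newcommand{\Ee}{\mathbf{E}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\XX}{\mathscr{X}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\GG}{\mathscr{G}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Kl}{\mathrm{Kl}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\eps}{\varepsilon}
\newcommand{\demi}{\tfrac12}
\newcommand{\ov}{\overline}
\newcommand{\mods}[1]{\,(\mathrm{mod}\,#1)}
\newcommand{\sums}{\sideset{}{^*}\sum}

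\begin{document}

\title{Galois orbits and non-vanishing of twisted $L$-functions of degree four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $100\%$ of the Dirichlet twists of the $L$-function of a modular elliptic curve over a quadratic field are non-zero at the central point. The same holds for symmetric cubes of newforms of even weight, and for Rankin--Selberg convolutions of newforms whose weights have opposite parity. The proof evaluates the first moment over almost every individual Galois orbit of characters. It uses two large sieve inequalities, one of which involves hyper-Kloosterman sums.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\pi$ be a unitary cuspidal automorphic representation of $\GL_d$ over $\Qq$, with conductor $N$ and $L$-function $L(s,\pi)=\sum\lambda(n)n^{-s}$. One expects that $L(\demi,\pi\otimes\chi)\neq0$ for $100\%$ of the primitive Dirichlet characters $\chi$, ordered by conductor. For $d=4$, even the existence of one such character is a recent theorem of Radziwi\l\l\ and Yang \cite{RY}. They obtain a proportion $\gg(\log Q)^{-4}$ of the characters of conductor about $Q$. In this paper we prove the expected statement for several classical $L$-functions of degree four, by studying the first moment
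\begin{equation}\label{moment}
\mathscr{M}_\pi(\chi)=\frac1{|\OO_m(\chi)|}\sum_{\chi'\in\OO_m(\chi)}L(\demi,\pi\otimes\chi').
\end{equation}
Here $m\geq1$ is fixed and
\[
\OO_m(\chi)=\{\chi^a:\ a\equiv1\mods m,\ (a,\operatorname{ord}\chi)=1\}
\]
is the Galois orbit of $\chi$ over $\Qq(\mu_m)$.

All $L$-functions are normalized to have centre $\demi$. An elliptic curve over a quadratic field $K$ is called \emph{modular} if there is a cuspidal representation of $\GL_2$ over $K$ corresponding to it at every place. This is always so when $K$ is real \cite{FLS}, and it is known in many cases when $K$ is imaginary \cite{CN}.

Our main result is the following (Theorem \ref{thmgeneral} is a more general form).

\begin{theorem}\label{thmmain}
Let $\pi$ be the automorphic representation of $\GL_4$ over $\Qq$, not necessarily cuspidal, whose $L$-function is one of the following:
\begin{enumerate}
\item $L(s,E/K\otimes\xi)$, where $E$ is a modular elliptic curve over a quadratic field $K$ and $\xi$ is a Hecke character of $K$ of finite order;
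\item $L(s,f_1\times f_2)$, where $f_1,f_2$ are holomorphic cuspidal newforms of weights $k_1>k_2\geq1$, with $k_1-k_2$ odd;
\item $L(s,\Sym^3f_1)$, where $f_1$ is a holomorphic cuspidal newform of even weight $k_1$ and trivial nebentypus.
\end{enumerate}
Then the number of primitive characters $\chi$ of conductor at most $Q$ with $L(\demi,\pi\otimes\chi)=0$ is $o(Q^2)$. The number of those whose conductor is coprime to that of $\pi$ is
\begin{equation}\label{rate}
\ll_\pi Q^2\,\frac{\log\log\log Q}{\log\log Q}.
\end{equation}
\end{theorem}

There are $\asymp Q^2$ primitive characters of conductor at most $Q$, so the exceptions have density zero. The theorem therefore also gives simultaneous non-vanishing for any finite number of these $L$-functions. Here are two consequences.

\begin{corollary}\label{cor}
\begin{enumerate}
\item Let $E$ be a modular elliptic curve over a quadratic field $K$, and let $H/K$ be any finite abelian extension. For $100\%$ of the primitive Dirichlet characters $\chi$, the $L$-function of $E/H$ twisted by $\chi\circ\mathrm{N}_{H/\Qq}$ is non-zero at the centre.
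\item Let $E/\Qq$ be an elliptic curve and $\varrho$ an odd irreducible two-dimensional Artin representation, with coprime conductors. For $100\%$ of the primitive characters $\chi$ unramified at the bad primes of $E$, we have
\[
(E(\ov\Qq)\otimes\varrho\otimes\chi)^{\mathrm{Gal}(\ov\Qq/\Qq)}=0.
\]
\end{enumerate}
\end{corollary}

The proof uses two properties of $\pi$.

\begin{definition}
We say that $\pi$ is \emph{arithmetic} if there is an $m\geq1$ with the following property: for every primitive $\chi$, the values $L(\demi,\pi\otimes\chi')$ with $\chi'\in\OO_m(\chi)$ are either all zero or all non-zero.

We say that $\pi$ is \emph{sparse} if there is a $\delta\in(0,1]$ such that, for $x\geq3$,
\begin{equation}\label{sparse}
\sum_{\substack{\ell\leq x\\ \ell\text{ prime}}}\frac{|\lambda(\ell)|}{\ell}\leq(1-\delta)\log\log x+O(1).
\end{equation}
\end{definition}

Let $\XX(Q)$ be the set of primitive characters whose conductor $q$ satisfies $Q<q\leq2Q$ and $(q,N)=1$. The analytic part of the paper does not need $\pi$ to be arithmetic.

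\begin{theorem}\label{thmmoment}
Let $d\in\{2,3,4\}$, and let $\pi$ be a unitary cuspidal representation of $\GL_d$ over $\Qq$ which is tempered at every place. If $d=4$, assume that $\pi$ is sparse. Let $m\geq1$. Then
\[
|\mathscr{M}_\pi(\chi)-1|\leq\frac1{\log\log Q}
\]
for all $\chi\in\XX(Q)$, with at most $O_{\pi,m}(Q^2\log\log\log Q/\log\log Q)$ exceptions.
\end{theorem}

\begin{theorem}\label{thmgeneral}
Let $\pi$ be as in Theorem \ref{thmmoment}, and assume that it is arithmetic. Then the conclusions of Theorem \ref{thmmain} hold for $\pi$.
\end{theorem}

\begin{remark}
For tempered cuspidal $\pi$, sparsity only asks that $|\lambda(\ell)|$ stay away from $1$ on a set of primes of positive density (see \S\ref{secexamples}). It follows from the Sato--Tate conjecture. We are not able to verify it for a general Siegel modular form of genus two, or for an abelian surface without extra endomorphisms, and we claim nothing unconditional in those cases. The situation is as follows.
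\begin{center}
\smallskip
\begin{tabular}{c|c|c}
\hline
Tempered cuspidal $\pi$ & Arithmetic & Sparse\\
\hline
elliptic curve over a quadratic field & \cite{Hida} & yes\\
$f_1\boxtimes f_2$, with $k_1-k_2$ odd & \cite{Sh1} & yes\\
$\Sym^3f_1$, with $k_1$ even & \cite{GR} & yes\\
cohomological of symplectic type & \cite{GR} & a hypothesis\\
\hline
\end{tabular}
\smallskip
\end{center}
The proof also needs the conductor to have prime factors of three different sizes. It says nothing about prime or prime power conductors.
\end{remark}

\subsection{Related works}
Averaging over Galois orbits to prove non-vanishing goes back to Rohrlich \cite{Ro}, who treated newforms twisted by characters with restricted ramification. Chinta \cite{Ch} treated elliptic curves over $\Qq$ and characters of prime conductor and large order. Pa\c{s}ol and \c{T}urca\c{s} \cite[Th.~5]{PT} recently proved non-vanishing for newforms of even weight and all characters of large conductor $q$ and order at least $q^{3/4+\eps}$. These are results in degree two, and we claim no novelty for the non-vanishing statement in that degree.

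In higher degree, Barthel and Ramakrishnan \cite{BR} found non-vanishing twists near the edge of the critical strip. Luo \cite{Luo} reached the centre for $d=3$ by averaging over factorable moduli. Radziwi\l\l\ and Yang \cite{RY} reached it for $d=4$ by combining Luo's method with a dispersion estimate. Their theorem applies to every cuspidal $\pi$ on $\GL_4$, and it evaluates the first moment over all primitive characters to a set of moduli of density zero. Li, Li and Lin \cite{LLL} obtained a power saving in the first moment for $\GL_3\times\GL_1$. They point out that a positive proportion in their family would call for a second moment which is not known at present.

When there are critical points other than the centre, congruences can give non-vanishing for characters of large $p$-power conductor; see \cite{DJR}. Such characters have density zero, and the method does not apply to elliptic curves. As far as we know, no positive proportion was previously known for any cuspidal $\pi$ on $\GL_4$.

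\subsection{Overview of the proof of Theorem \ref{thmmoment}}
Take $d=4$. The approximate functional equation expresses $L(\demi,\pi\otimes\chi)$ as a first sum of length $X$ and a dual sum of length $Y$, with $XY=Q^4$. The large sieve bounds the mean square of a dyadic block of length $M$ by $O(1+M/Q^2)$. This is never $o(1)$, and we must find a gain in every block by averaging over the orbit.

\subsubsection*{Averaging at one prime}
Let $\chi$ be a typical character, and let $p$ be a prime factor of its conductor $q=pr$ which is not too small. The large prime factors of $p-1$ do not divide $\varphi(r)$. Galois conjugation can therefore move the component of $\chi$ at $p$ through most of a large coset while fixing the component $\chi_r$. This reduces \eqref{moment} to moments over the characters modulo $p$, twisted by a few roots of unity $g\in\Ff_p^\times$. The two sums become
\[
\sum_{n\equiv g\mods p}\frac{\lambda(n)\chi_r(n)}{\sqrt n}
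\qquad\text{and}\qquad
\frac1{\sqrt p}\sum_n\frac{\ov{\lambda(n)\chi_r(n)}}{\sqrt n}\,\Kl_4(gn\,\ov{Nr^4};p).
\]
This arrangement, with twisted moments split by an unbalanced functional equation into a congruence sum and a sum of a trace function, is as in \cite[\S\S4--5]{FKMS}. Since we want to treat individual orbits, we may not use cancellation between different $\chi_r$. We bound both sums in mean square.

\subsubsection*{The dual sum}
We prove a large sieve inequality which allows a Kloosterman factor depending on $r$. It saves $p^{1/4}$ when $M\leq(Q/p)^2$, and it replaces the estimate of Luo. Following \cite{RY}, we use two primes. One exceeds a large power of $\log Q$ and handles most of the blocks. The other is below a small power of $\log Q$ and handles the blocks close to $Q^2$.

\subsubsection*{The first sum}
We are forced to take $X$ slightly larger than $Q^2$. For the last blocks we use a third prime $p$, which is very large. The progression $n\equiv g\mods p$ then has many more terms than there are characters $\chi_r$. This leaves room to sift, so that the large sieve depends on the mean of $|\lambda(n)|$ rather than its mean square. By \eqref{sparse} we gain a power of $\log Q$. Savings of this kind go back to Elliott, Moreno and Shahidi \cite{EMS}, and were combined with the sieve by Holowinsky \cite{Ho}.

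\subsection{Structure of the paper}
\begin{itemize}
\item In \S\ref{seclarge} we prove the two large sieve inequalities.
\item In \S\ref{secorbits} we describe typical characters and reduce Galois averages to averages at one prime.
\item In \S\ref{secafe} we apply the approximate functional equation.
\item The first sum is bounded in \S\ref{secfirst} and the dual sum in \S\ref{secdual}.
\item In \S\ref{secproofs} we deduce the results stated above.
\end{itemize}

\subsection*{Notation}
The letters $p$ and $\ell$ denote primes. We put $e(x)=e^{2\pi ix}$ and write $\|x\|$ for the distance from a real number $x$ to $\Zz$. A starred sum runs over primitive characters or over reduced residues. An integer is \emph{$z$-smooth} if it has no prime factor $>z$, and \emph{$z$-rough} if it has no prime factor $\leq z$. We write $d_4$ for the four-fold divisor function, and
\[
\LL=\log Q,\qquad\LL_2=\log\LL,\qquad\LL_3=\log\LL_2 .
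\]
From \S\ref{secorbits} to \S\ref{secproofmoment}, $\pi$ and $m$ are as in Theorem \ref{thmmoment}, implied constants may depend on them, and $Q$ is large. When $d\leq3$ we put $\delta=1$ and do not assume \eqref{sparse}.

\section{Large sieve inequalities}\label{seclarge}

\subsection{Standard estimates}
We use the additive and multiplicative large sieve \cite[Th.~7.7, Th.~7.13]{IK}. We also use Shiu's theorem \cite{Shiu} in the following form. If $G$ is multiplicative with $0\leq G\leq d_4^{\,4}$, if $p\nmid g$ and if $x\geq p^2$, then
\begin{equation}\label{shiu}
\sum_{\substack{n\leq x\\ n\equiv g\mods p}}G(n)\ll\frac{x}{p\log x}\exp\Big(\sum_{\ell\leq x}\frac{G(\ell)}\ell\Big).
\end{equation}
For $\pi$ tempered and cuspidal of degree $d\leq4$, we have $|\lambda(n)|\leq d_4(n)$, and Rankin--Selberg theory gives
\begin{equation}\label{RS}
\sum_{n\leq x}|\lambda(n)|^2\ll x,\qquad\sum_{\ell\leq x}\frac{|\lambda(\ell)|^2}\ell=\log\log x+O(1).
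\end{equation}

\subsection{Sifted sequences in a progression}
The next lemma is the inequality of Bombieri and Davenport \cite{BD}, restricted to a progression.

\begin{lemma}\label{lemsifted}
Let $1\leq z<p$ and $R\geq1$. Let $(\beta_n)$ be supported on the $z$-rough integers $1\leq n\leq x$ with $n\equiv g\mods p$. Then
\[
\sum_{\substack{r\leq R\\ p\nmid r}}\ \sums_{\chi\mods r}\Big|\sum_n\beta_n\chi(n)\Big|^2\ll\frac{x/p+R^2z^2}{\log2z}\sum_n|\beta_n|^2 .
\]
\end{lemma}

\begin{proof}
Put $S(y)=\sum\beta_ne(ny)$ and write $n=g+pj$. The points $pa/k$ with $k\leq Rz$, $p\nmid k$ and $(a,k)=1$ are $(Rz)^{-2}$-spaced modulo $1$. The additive large sieve in the variable $j$ gives
\begin{equation}\label{add}
\sum_{\substack{k\leq Rz\\ p\nmid k}}\ \sums_{a\mods k}|S(a/k)|^2\ll(x/p+R^2z^2)\sum_n|\beta_n|^2 .
\end{equation}
Let $\chi$ be primitive modulo $r$. Let $k=rt$, with $t\leq z$ squarefree and coprime to $r$. For $z$-rough $n$, the Chinese remainder theorem gives
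\[
\sums_{a\mods k}\ov\chi(a)e(an/k)=\mu(t)\ov\chi(t)\tau(\ov\chi)\chi(n),
\]
where the Gauss sum $\tau(\ov\chi)$ has modulus $\sqrt r$. We apply Parseval's identity on $(\Zz/k\Zz)^\times$ and keep only these characters. The left side of \eqref{add} is then at least
\[
\sum_{\substack{r\leq R\\ p\nmid r}}\Big(\frac r{\varphi(r)}\sum_{\substack{t\leq z\\ (t,r)=1}}\frac{\mu(t)^2}{\varphi(t)}\Big)\sums_{\chi\mods r}\Big|\sum_n\beta_n\chi(n)\Big|^2 .
\]
The expression in parentheses is at least $\sum_{t\leq z}\mu(t)^2/\varphi(t)\gg\log2z$.
\end{proof}

\subsection{A large sieve with hyper-Kloosterman sums}
For $x\in\Ff_p^\times$, let
\[
\Kl_d(x;p)=p^{-(d-1)/2}\sum_{x_1\cdots x_d=x}e\Big(\frac{x_1+\cdots+x_d}p\Big),
\]
and put $\Kl_d(0;p)=0$. The following bounds are standard; we recall the reason for the second.

\begin{lemma}\label{lemcorr}
Let $d\geq2$. Then $|\Kl_d(x;p)|\leq d$, and for $u,v,b\in\Ff_p^\times$ we have
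\[
\Big|\sum_{x\in\Ff_p}\Kl_d(ux;p)\ov{\Kl_d(vx;p)}\,e(bx/p)\Big|\leq d^2\sqrt p .
\]
\end{lemma}

\begin{proof}
By results of Deligne \cite[Th.~4.1.1]{Katz}, $\Kl_d$ is, up to sign, the trace function of a lisse sheaf on $\mathbf G_m$ of rank $d$ and weight $0$. This sheaf is tame at $0$, and all its slopes at $\infty$ equal $1/d$. The first bound follows.

The summand is the trace function of a lisse sheaf of rank $d^2$ and weight $0$, tame at $0$. Since $1/d<1$ and $b\neq0$, all its slopes at $\infty$ equal $1$. Hence $H^0_c=H^2_c=0$, and $\dim H^1_c=d^2$ by the Euler--Poincar\'e formula. The trace formula and Deligne's Riemann hypothesis give the second bound.
\end{proof}

\begin{proposition}\label{propkl}
Let $d\geq2$, $R\geq1$ and $x\geq1$. For each $r\leq R$, let $u_r\in\Ff_p^\times$ be arbitrary. For any complex numbers $\beta_n$, we have
\[
\sum_{r\leq R}\ \sums_{\chi\mods r}\Big|\sum_{n\leq x}\beta_n\chi(n)\Kl_d(u_rn;p)\Big|^2\ll_d\sqrt p\,(x+R^2)\sum_{n\leq x}|\beta_n|^2 .
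\]
\end{proposition}

\begin{proof}
Let $y$ run over the reduced fractions $a/r$ modulo $1$ with $r\leq R$, and put $K_y(n)=\Kl_d(u_rn;p)$. Expanding each $\chi$ by Gauss sums, we bound the left side by
\[
\sum_y\Big|\sum_{n\leq x}\beta_nK_y(n)e(ny)\Big|^2 .
\]
Fix a smooth compactly supported function $W\geq0$ with $W\geq1$ on $[0,1]$. By duality, it suffices to show that
\begin{equation}\label{dual}
\sum_{n\in\Zz}W(n/x)\Big|\sum_yc_yK_y(n)e(ny)\Big|^2\ll\sqrt p\,(x+R^2)\sum_y|c_y|^2
\end{equation}
for all complex numbers $c_y$. Write
\[
K_y(n)\ov{K_{y'}(n)}=\sum_{b\in\Ff_p}k_{y,y'}(b)e(bn/p).
\]
By Lemma \ref{lemcorr}, we have $|k_{y,y'}(b)|\leq d^2\kappa(b)$, where $\kappa(0)=1$ and $\kappa(b)=p^{-1/2}$ for $b\neq0$. By Poisson summation, the left side of \eqref{dual} is
\[
\ll\sum_{b\in\Ff_p}\kappa(b)\sum_{y,y'}\frac{x\,(|c_y|^2+|c_{y'}|^2)}{(1+x\|y-y'+b/p\|)^2}.
\]
The fractions are $R^{-2}$-spaced, so $\sum_yx(1+x\|y-t\|)^{-2}\ll x+R^2$ for every real $t$. Since $\sum_b\kappa(b)\leq2\sqrt p$, we obtain \eqref{dual}.
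\end{proof}

\section{Averages over Galois orbits}\label{secorbits}

\subsection{Typical characters}
Put $T=\LL_2^8$; we may assume that $T>2mN$. For each prime $p$, write
\[
p-1=w_ph_p,\qquad\text{with $w_p$ $T$-smooth and $h_p$ $T$-rough}.
\]
We use the three intervals
\[
I_1=(\LL_2^{80},\ \LL^{\delta/10}],\qquad I_2=(\LL^{100},\ \exp(\LL_2^2)],\qquad I_3=(Q^{1/\LL_2},\ Q^{1/10}].
\]
A prime $p$ in one of them is called \emph{suitable} if
\begin{equation}\label{suitable}
w_p\leq\min(p,\LL^\delta)^{1/10}.
\end{equation}

\begin{definition}
An integer $q\in(Q,2Q]$ coprime to $N$ is \emph{admissible} if:
\begin{enumerate}
\item[(A1)] for $j=1,2,3$, it has a suitable prime factor in $I_j$, the least of which is denoted $p_j(q)$;
\item[(A2)] neither $q$ nor $\varphi(q)$ is divisible by the square of a prime $\ell>T$;
\item[(A3)] the sum of $\ell^{-1/4}$ over the primes $\ell>T$ dividing $\varphi(q)$ is at most $1$.
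\end{enumerate}
Let $\Omega$ be the set of $\chi\in\XX(Q)$ whose conductor $q$ is admissible and whose order is divisible by every prime $\ell>T$ dividing $\varphi(q)$.
\end{definition}

\begin{lemma}\label{lemtypical}
We have $|\XX(Q)\smallsetminus\Omega|\ll Q^2\LL_3/\LL_2$.
\end{lemma}

\begin{proof}
By the Brun--Titchmarsh inequality, the sum of $1/p$ over $p\leq2Q$ with $p\equiv1\mods k$ is $\ll\LL_2/\varphi(k)$. Hence $\ell\mid\varphi(q)$ for $O(Q\LL_2/\ell)$ integers $q\leq2Q$.

If $\ell^2\mid\varphi(q)$ and $\ell^2\nmid q$, then $q$ has a prime factor $\equiv1\mods{\ell^2}$ or two prime factors $\equiv1\mods\ell$. So (A2) fails for $O(Q\LL_2^2/T)$ moduli. The sum in (A3) has mean value $\ll\LL_2T^{-1/4}=1/\LL_2$, so (A3) fails for $O(Q/\LL_2)$ moduli. If $\ell\mid\varphi(q)$, then at most $\varphi(q)/\ell$ characters modulo $q$ have order coprime to $\ell$. The condition on the order therefore removes $O(Q^2\LL_2/T)$ characters.

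It remains to consider (A1). Let $x\geq T^4$. We use Brun--Titchmarsh for $\ell^k\leq\sqrt x$ and the trivial bound for larger $\ell^k$, and find
\[
\sum_{x<p\leq2x}\log w_p=\sum_{\ell\leq T}\sum_{k\geq1}(\log\ell)\,\big|\{x<p\leq2x:\ \ell^k\mid p-1\}\big|\ll\frac{x\log T}{\log x}+T\sqrt x\ll\frac{x\log T}{\log x}.
\]
A prime which is not suitable satisfies $1\ll(\log w_p)(1/\log p+1/\LL_2)$. Each $I_j$ lies above $T^{10}$. Summing over dyadic ranges, we get
\[
\sum_{\substack{p\in I_j\\ p\text{ not suitable}}}\frac1p\ll1+\frac{\LL_3\log T}{\LL_2}\ll1 .
\]
On the other hand, $\sum_{p\in I_j}1/p\geq\log(\LL_2/\LL_3)-O(1)$. By the upper bound sieve, only $O(Q\LL_3/\LL_2)$ integers $q\leq2Q$ have no suitable prime factor in $I_j$.
\end{proof}

\subsection{Averaging at one prime}\label{secone}
For a function $F$ on characters and a subset $\mathscr S$ of $\XX(Q)$, put
\[
\|F\|_{\mathscr S}^2=\frac1{Q^2}\sum_{\chi\in\mathscr S}|F(\chi)|^2,\qquad\|F\|=\|F\|_{\XX(Q)}.
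\]
The sets $\OO_m(\chi)$ are the orbits of the group $\GG=\{a\in\widehat\Zz^\times:a\equiv1\mods m\}$. This action preserves the conductor, the order and the parity of a character, so it preserves $\Omega$. Let $\Ee F(\chi)$ be the mean of $F$ over $\OO_m(\chi)$. The operator $\Ee$ is an orthogonal projection on the functions on any $\GG$-stable subset of $\XX(Q)$.

Fix $j$ and a suitable prime $p\in I_j$, and write $w=w_p$ and $h=h_p$. Let $\XX_p$ be the set of $\chi\in\XX(Q)$ whose conductor $q$ is admissible with $p_j(q)=p$, and let $\Omega_p=\Omega\cap\XX_p$. Suppose that $\Omega_p$ is not empty. Then (A2) shows that $h$ is squarefree, and (A3) gives
\begin{equation}\label{hbounds}
\frac h{\varphi(h)}\ll1,\qquad\sum_{\nu\mid h}\nu^{-1/4}\ll1 .
\end{equation}

Let $\chi\in\Omega_p$ have conductor $q=pr$. By (A2), we have $p\nmid r$ and $(h,\varphi(r))=1$. We can write uniquely
\[
\chi=\chi_r\rho\psi,
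\]
where $\chi_r$ is primitive modulo $r$, and $\rho,\psi$ are characters modulo $p$ with $\rho^w=\psi^h=1$. The order of $\chi_r\rho$ is coprime to $h$. By the definition of $\Omega$, the order of $\psi$ is then exactly $h$.

Since $(h,m)=1$, the group $\prod_{\ell\mid h}\Zz_\ell^\times$ is a subgroup of $\GG$. It fixes $\chi_r\rho$ and permutes the characters of order $h$ modulo $p$ transitively. The mean of $F$ over this subgroup is
\begin{equation}\label{Ep}
\Ee_pF(\chi)=\frac1{\varphi(h)}\sum_{\operatorname{ord}\psi'=h}F(\chi_r\rho\psi'),
\end{equation}
and $\Ee F=\Ee(\Ee_pF)$ on $\Omega_p$.

\subsection{Reduction to twisted moments}
Suppose that $F$ is defined on all characters, primitive or not, to the moduli $q\in(Q,2Q]$ coprime to $N$. For $g\in\Ff_p^\times$, define the twisted moment
\[
F_g(\chi_r)=\frac1{p-1}\sum_{\theta\mods p}\ov\theta(g)F(\chi_r\theta).
\]
With $R=Q/p$, put
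\[
B_p(F)^2=\max_{g\in\Ff_p^\times}\ \frac1{R^2}\sum_{\substack{R<r\leq2R\\ (r,pN)=1}}\ \sums_{\chi_r\mods r}|F_g(\chi_r)|^2 .
\]

\begin{proposition}\label{propaverage}
For each $j\in\{1,2,3\}$, we have
\[
\|\Ee F\|_\Omega^2\ll\LL_2\,\|F\|\max_{\substack{p\in I_j\\ p\text{ suitable}}}w_pB_p(F).
\]
\end{proposition}

\begin{proof}
Fix $p$ with $\Omega_p$ not empty, and put $B=B_p(F)$. Define $F^*(\chi_r\theta)$ to be $F(\chi_r\theta)$ for $\theta\neq1$, and $0$ for $\theta=1$. Fourier inversion gives
\[
F^*_g=F_g-\frac1{p-1}\sum_{g'}F_{g'},
\]
so that $B_p(F^*)\leq2B$. Since $h>1$, replacing $F$ by $F^*$ does not change \eqref{Ep}.

Let $\Psi$ be the cyclic group of characters modulo $p$ of order dividing $h$. For $\nu\mid h$, let $\Psi^\nu$ be its subgroup of index $\nu$. By M\"obius inversion,
\begin{equation}\label{mobius}
\Ee_pF(\chi)=\frac h{\varphi(h)}\sum_{\nu\mid h}\frac{\mu(\nu)}\nu\Phi_\nu(\chi),\qquad\Phi_\nu(\chi)=\frac\nu h\sum_{\psi'\in\Psi^\nu}F^*(\chi_r\rho\psi').
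\end{equation}
The function $\Phi_\nu$ depends only on the pair $(\chi_r,\rho)$, and each pair comes from at most $h$ elements of $\Omega_p$. We bound $\Phi_\nu$ in two ways.

First, the annihilator of $\Psi^\nu$ in $\Ff_p^\times$ is the group of $w\nu$-th roots of unity. Hence
\[
\Phi_\nu(\chi)=\sum_{g^{w\nu}=1}\rho(g)F_g^*(\chi_r).
\]
There are $w$ choices of $\rho$, so Minkowski's inequality gives
\[
\|\Phi_\nu\|_{\Omega_p}^2\leq\frac{hw}{Q^2}(2w\nu RB)^2\leq\frac{4w^2\nu^2B^2}p .
\]

Second, the Cauchy--Schwarz inequality gives
\[
|\Phi_\nu(\chi)|^2\leq\frac\nu h\sum_{\psi'\in\Psi}|F^*(\chi_r\rho\psi')|^2 .
\]
Since $F^*$ vanishes at the imprimitive characters, it follows that $\|\Phi_\nu\|_{\Omega_p}^2\leq\nu\|F\|_{\XX_p}^2$.

The geometric mean of these two bounds is
\[
\|\Phi_\nu\|^2_{\Omega_p}\leq2\nu^{3/2}wB\,p^{-1/2}\|F\|_{\XX_p}.
\]
By \eqref{mobius} and \eqref{hbounds}, we deduce that
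\[
\|\Ee F\|_{\Omega_p}^2\leq\|\Ee_pF\|_{\Omega_p}^2\ll wB\,p^{-1/2}\|F\|_{\XX_p}.
\]
The sets $\Omega_p$ partition $\Omega$, and the sets $\XX_p$ are disjoint. We sum over $p$ by the Cauchy--Schwarz inequality, using $\sum_{p\in I_j}1/p\ll\LL_2$.
\end{proof}

\section{The approximate functional equation}\label{secafe}

For any character $\chi$ modulo $q$, put $\eps(\chi)=q^{-1/2}\sum_{x\mods q}\chi(x)e(x/q)$.

Let $\chi\in\XX(Q)$ have conductor $q$ and parity $\pm$. Then $L(s,\pi\otimes\chi)=\sum\lambda(n)\chi(n)n^{-s}$ is entire and has conductor $Nq^d$. Its gamma factor $\gamma_\pm(s)$ is holomorphic for $\operatorname{Re}s>0$, because $\pi_\infty$ is tempered. Its root number is $\chi(N)\eps(\chi)^d$ times a number of modulus $1$ which depends only on $q$ and the parity (see \cite{BR,Luo}). Put
\[
V_\pm(y)=\frac1{2\pi i}\int_{(2)}\frac{\gamma_\pm(\demi+u)}{\gamma_\pm(\demi)}y^{-u}\frac{du}u .
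\]
The usual contour shift, as in \cite[Th.~5.3]{IK}, gives for any $X>0$
\begin{multline}\label{afe}
L(\demi,\pi\otimes\chi)=\sum_{n\geq1}\frac{\lambda(n)\chi(n)}{\sqrt n}V_\pm\Big(\frac nX\Big)\\
+c_\pm(q)\,\chi(N)\eps(\chi)^d\sum_{n\geq1}\frac{\ov{\lambda(n)\chi(n)}}{\sqrt n}\,\ov{V_\pm\Big(\frac{nX}{Nq^d}\Big)},
\end{multline}
with $|c_\pm(q)|=1$.

Let $M\geq\demi$. Consider the sequences $(\alpha_n)$ supported on $M<n\leq2M$ with $|\alpha_n|\leq|\lambda(n)|/\sqrt n$. For such a sequence, put
\[
S_1(\chi)=\sum_n\alpha_n\chi(n),\qquad S_2(\chi)=\chi(N)\eps(\chi)^d\sum_n\alpha_n\ov\chi(n).
\]
For $i=1,2$, let $\Delta_i(M)$ be the supremum of $\|\Ee S_i\|_\Omega$ over all these sequences. By \eqref{RS} we have $\sum|\alpha_n|^2\ll1$. The large sieve therefore gives
\begin{equation}\label{trivial}
\|S_i\|\ll(1+M/Q^2)^{1/2},\qquad\Delta_i(M)\ll(1+M/Q^2)^{1/2}.
\end{equation}

\begin{proposition}\label{propafe}
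Let $X,Y\geq1$ satisfy $XY=Q^d$. Then, with $M$ running over powers of $2$,
\[
\|\mathscr M_\pi-1\|_\Omega\ll X^{-1/4}+\sum_{M\geq1}\Delta_1(M)\min\Big(1,\frac XM\Big)^2+\sum_{M\geq1/2}\Delta_2(M)\min\Big(1,\frac YM\Big)^2 .
\]
\end{proposition}

\begin{proof}
Moving the contour shows that $V_\pm(y)$ equals $1$ plus the same integral over $\operatorname{Re}u=-1/4$. In particular, the term $n=1$ of the first sum in \eqref{afe} is $1+O(X^{-1/4})$. We split the rest of the first sum, and the whole of the second, into dyadic blocks.

In a block of the second sum, the argument of $V_\pm$ is
\[
\frac nY\cdot\frac{Q^d}{Nq^d},
\]
and the second factor is $\asymp1$. We represent $V_\pm$ by the integral over $\operatorname{Re}u=2$ if $M>Y$, and by $1$ plus the integral over $\operatorname{Re}u=-1/4$ if $M\leq Y$. The factors depending on $q$ and the parity are bounded and constant on orbits, so they may be taken outside $\Ee$. The factor $(n/Y)^{-u}$ is $O(\min(1,Y/M)^2)$, and it is absorbed into $\alpha_n$. The integrals converge absolutely by Stirling's formula. By Minkowski's inequality, the block contributes $O(\Delta_2(M)\min(1,Y/M)^2)$.

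The blocks of the first sum are treated in the same way.
\end{proof}

In what follows we put
\[
M_0=Q^2\exp(-2\LL_2^2),\qquad Y_0=Q^2\LL^{-\delta/5}.
\]
Thus $M_0\leq(Q/p)^2$ for $p\in I_2$, and $Y_0\leq(Q/p)^2$ for $p\in I_1$.

\section{Analysis of the first sum}\label{secfirst}

The twisted moments of $S_1$ are
\begin{equation}\label{S1g}
(S_1)_g(\chi_r)=\sum_{n\equiv g\mods p}\alpha_n\chi_r(n).
\end{equation}

\subsection{The initial terms}

\begin{lemma}\label{leminitial}
For $1\leq M\leq\LL$, we have $\Delta_1(M)\ll\LL^{-1/3}$.
\end{lemma}

\begin{proof}
We use \S\ref{secone} with $j=3$. Let $\chi\in\Omega_p$ and $1<n\leq2\LL$. Let $\nu\mid h$ be the order of $n^w$ in $\Ff_p^\times$. As $\psi'$ runs over the characters of order $h$, the value $\psi'(n)$ runs uniformly over the primitive $\nu$-th roots of unity. By \eqref{Ep} and \eqref{hbounds}, the $\Ee_p$-mean of $\chi(n)$ has modulus at most $1/\varphi(\nu)\ll1/\nu$.

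The prime $p$ divides the positive integer $n^{w\nu}-1$, so $w\nu\log n>\log p>\LL/\LL_2$. By \eqref{suitable}, this gives $\nu\gg\LL^{9/10}\LL_2^{-2}$. Since $\sum|\alpha_n|\ll\LL^{1/2}$, we have $\Ee_pS_1\ll\LL^{-2/5}\LL_2^2$ at every point of $\Omega_p$. The same bound then holds for $\Ee S_1$.
\end{proof}

\subsection{The middle range}

\begin{lemma}\label{lemmiddle}
For $\LL<M\leq M_0$, we have $\Delta_1(M)\ll\LL^{1/10}M^{-1/5}+\LL^{-2}$.
\end{lemma}

\begin{proof}
Let $p\in I_2$ be suitable, so that $M\leq R^2$. By \eqref{S1g} and Lemma \ref{lemsifted} with $z=1$,
\[
B_p(S_1)^2\ll\max_g\ \frac1M\sum_{\substack{M<n\leq2M\\ n\equiv g\mods p}}d_4(n)^2 .
\]
If $M\leq p^2$, the divisor bound shows that this is $\ll M^{-9/10}+p^{-9/10}$. If $M>p^2$, it is $\ll\LL^{15}/p$ by \eqref{shiu}. As $p>\LL^{100}$, we have in both cases
\[
B_p(S_1)\ll M^{-9/20}+\LL^{-40}.
\]
We conclude by Proposition \ref{propaverage}, since $\|S_1\|\ll1$ and $w_p\leq\LL^{1/10}$.
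\end{proof}

\subsection{The range near $Q^2$}
This is the only place where sparsity is used.

\begin{proposition}\label{propcritical}
Assume \eqref{sparse}. For $M_0<M\leq Q^3$, we have
\[
\Delta_1(M)\ll\LL^{-2\delta/5}(1+M/Q^2)^{1/2}.
\]
\end{proposition}

\begin{proof}
Let $p\in I_3$ be suitable. We will show that
\begin{equation}\label{Bcritical}
B_p(S_1)\ll(M/Q^2)^{1/2}\LL^{-\delta}\LL_2^{34}.
\end{equation}
Together with Proposition \ref{propaverage}, \eqref{trivial} and \eqref{suitable}, this gives
\[
\|\Ee S_1\|^2_\Omega\ll\LL_2^{35}\LL^{-9\delta/10}(1+M/Q^2),
\]
which implies the result.

Put $z=Q^{1/\LL_2^4}$ and $D=Q^{1/\LL_2^2}$. Since $p>Q^{1/\LL_2}$, we have
\begin{equation}\label{room}
\frac M{Dp}\geq R^2\,\frac p{D\exp(2\LL_2^2)}\geq R^2z^2 .
\end{equation}
In \eqref{S1g}, write $n=st$, where $s$ is $z$-smooth and $t$ is $z$-rough. Note that $p\nmid s$, and that $\lambda(n)=\lambda(s)\lambda(t)$.

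\smallskip
\emph{The terms with $s\leq D$.} Fix $s$. The variable $t\leq2M/s$ lies in a fixed invertible class modulo $p$, and $2M/s\geq p^2$. We apply \eqref{shiu} to the restriction of $d_4^{\,2}$ to $z$-rough integers. This gives
\[
\sum_t|\alpha_{st}|^2\ll\frac{|\lambda(s)|^2}M\cdot\frac M{sp\LL}\Big(\frac\LL{\log z}\Big)^{16}=\frac{|\lambda(s)|^2\LL_2^{64}}{sp\LL},
\]
where the sum is over the $t$ which occur in \eqref{S1g}. By Lemma \ref{lemsifted} and \eqref{room},
\[
\frac1{R^2}\sum_{\substack{r\leq2R\\ p\nmid r}}\ \sums_{\chi_r}\Big|\sum_t\alpha_{st}\chi_r(t)\Big|^2\ll\frac M{R^2sp\log z}\cdot\frac{|\lambda(s)|^2\LL_2^{64}}{sp\LL}=\frac M{Q^2}\cdot\frac{|\lambda(s)|^2}{s^2}\cdot\frac{\LL_2^{68}}{\LL^2}.
\]
We now sum over $s$ by Minkowski's inequality. By \eqref{sparse},
\[
\sum_{s\ z\text{-smooth}}\frac{|\lambda(s)|}s\ll\exp\Big(\sum_{\ell\leq z}\frac{|\lambda(\ell)|}\ell\Big)\ll\LL^{1-\delta}.
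\]
The contribution of these terms therefore satisfies \eqref{Bcritical}.

\smallskip
\emph{The terms with $s>D$.} Each such $n$ has a $z$-smooth divisor in $(D,Dz]$. By Rankin's trick, the number of these $n\leq2M$ with $n\equiv g\mods p$ is
\[
\ll\frac Mp\sum_{\substack{s>D\\ s\ z\text{-smooth}}}\frac1s\leq\frac Mp\,D^{-1/\log z}\prod_{\ell\leq z}\big(1-\ell^{-1+1/\log z}\big)^{-1}\ll\frac Mp\exp(-\LL_2^2)\LL^{O(1)}.
\]
By the Cauchy--Schwarz inequality and \eqref{shiu} for $d_4^{\,4}$, the sum of $|\alpha_n|^2$ over these $n$ is $\ll p^{-1}\LL^{-2}$. We apply Lemma \ref{lemsifted} without sifting, and note that $M/p\geq R^2$. The contribution to $B_p(S_1)$ is
\[
\ll\Big(\frac M{pR^2}\cdot\frac1{p\LL^2}\Big)^{1/2}=(M/Q^2)^{1/2}\LL^{-1}.
\]
This proves \eqref{Bcritical}.
\end{proof}

\section{Analysis of the dual sum}\label{secdual}

\begin{proposition}\label{propdual}
For $\demi\leq M\leq M_0$, we have $\Delta_2(M)\ll\LL^{-2}$. For every $M\geq\demi$, we have
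\[
\Delta_2(M)\ll\LL_2^{-5}(1+M/Y_0)^{1/2}.
\]
\end{proposition}

\begin{proof}
Let $p$ be a suitable prime and $p\nmid r$. For every character $\theta$ modulo $p$, including the trivial one, we have
\[
\eps(\chi_r\theta)=\chi_r(p)\theta(r)\eps(\chi_r)\eps(\theta).
\]
Opening the Gauss sums gives, for $x\in\Ff_p^\times$,
\[
\frac1{p-1}\sum_{\theta\mods p}\eps(\theta)^d\,\ov\theta(x)=\frac{\Kl_d(x;p)}{\sqrt p}.
\]
Hence
\[
(S_2)_g(\chi_r)=\frac{\chi_r(Np^d)\eps(\chi_r)^d}{\sqrt p}\sum_n\alpha_n\ov\chi_r(n)\Kl_d(gn\,\ov{Nr^d};p),
\]
where $\ov{Nr^d}$ is the inverse of $Nr^d$ modulo $p$. Proposition \ref{propkl} gives $B_p(S_2)^2\ll p^{-1/2}(1+M/R^2)$. By \eqref{suitable}, it follows that
\begin{equation}\label{Bdual}
w_pB_p(S_2)\ll p^{-3/20}(1+M/R^2)^{1/2}.
\end{equation}

If $M\leq M_0$ and $p\in I_2$, the right side of \eqref{Bdual} is $\ll\LL^{-15}$. The first bound then follows from Proposition \ref{propaverage} with $j=2$ and \eqref{trivial}.

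If $p\in I_1$, the right side of \eqref{Bdual} is $\ll\LL_2^{-12}(1+M/Y_0)^{1/2}$. Proposition \ref{propaverage} with $j=1$ and \eqref{trivial} give $\Delta_2(M)^2\ll\LL_2^{-11}(1+M/Y_0)$, which implies the second bound.
\end{proof}

\section{Completion of the proofs}\label{secproofs}

\subsection{Proof of Theorem \ref{thmmoment}}\label{secproofmoment}
We apply Proposition \ref{propafe}. By Lemmas \ref{leminitial} and \ref{lemmiddle} and Proposition \ref{propdual}, the terms with $M\leq M_0$ in both sums contribute $O(\LL^{-1/10})$.

If $d\leq3$, we take $X=Q^{3/2}$, so that $Y\leq Q^{3/2}$. By \eqref{trivial}, the terms with $M>M_0$ contribute $O(Q^{-1/2})$.

If $d=4$, we take
\[
X=Q^2\LL^{\delta/5},\qquad Y=Y_0 .
\]
There are $O(\LL_2^2)$ powers of $2$ between $M_0$ and $X$. By Proposition \ref{propcritical}, the terms of the first sum with $M_0<M\leq Q^3$ contribute
\[
\ll\LL^{-2\delta/5}(\LL_2^2+\LL^{\delta/10})\ll\LL^{-3\delta/10}.
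\]
By \eqref{trivial}, those with $M>Q^3$ contribute $O(Q^{-1})$. By Proposition \ref{propdual}, the terms of the second sum with $M>M_0$ contribute $O(\LL_2^{-5}\cdot\LL_2^2)$.

In all cases, we have shown that
\[
\|\mathscr M_\pi-1\|_\Omega\ll\LL_2^{-3}.
\]
Hence $|\mathscr M_\pi(\chi)-1|>1/\LL_2$ for only $O(Q^2\LL_2^{-4})$ characters $\chi\in\Omega$. Lemma \ref{lemtypical} completes the proof. \qed

\subsection{Proof of Theorem \ref{thmgeneral}}
Choose $m$ as in the definition of an arithmetic representation. If $L(\demi,\pi\otimes\chi)=0$, then $\mathscr M_\pi(\chi)=0$. Theorem \ref{thmmoment}, summed over dyadic ranges of the conductor, gives \eqref{rate}.

A general primitive character is a product $\chi_0\chi_1$ of primitive characters, where the conductor $q_0$ of $\chi_0$ divides a power of $N$ and that of $\chi_1$ is coprime to $N$. For fixed $\chi_0$, the representation $\pi\otimes\chi_0$ is cuspidal and tempered, and it is sparse if $\pi$ is. It is arithmetic, with $m$ replaced by $m\operatorname{ord}\chi_0$. So each $\chi_0$ accounts for $o(Q^2)$ vanishing twists.

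The number of characters of conductor at most $Q$ with $q_0>Z$ is at most $Q^2\sum_{q_0>Z}1/q_0$. The series $\sum1/q_0$ converges, so we conclude by letting $Z\to\infty$. \qed

\subsection{Proof of Theorem \ref{thmmain}}\label{secexamples}
The isobaric representation $\pi$ exists, and corresponds at every place to the expected local parameter. This is automorphic induction \cite{AC} in case (1), a theorem of Ramakrishnan \cite{Ra} in case (2), and a theorem of Kim and Shahidi \cite{KS} in case (3). It is tempered everywhere, because elliptic curves and holomorphic newforms have tempered local components. Its archimedean parameter is the sum of the parameters of two discrete series, of respective weights
\[
(2,2),\qquad(k_1+k_2-1,\ k_1-k_2+1),\qquad(3k_1-2,\ k_1).
\]
All these weights are even.

To prove that a representation is arithmetic, it suffices to find a number field $k$ such that
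\begin{equation}\label{equiv}
L(\demi,\pi\otimes\chi)=0\iff L(\demi,\pi\otimes\chi^\sigma)=0\qquad\text{for all }\sigma\in\mathrm{Aut}(\Cc/k).
\end{equation}
Indeed, choose $m$ with $k\cap\Qq^{\mathrm{ab}}\subset\Qq(\mu_m)$. Then every automorphism of $\Qq^{\mathrm{ab}}$ over $\Qq(\mu_m)$ extends to an automorphism of $\Cc$ over $k$.

\subsubsection*{The non-cuspidal case}
The two archimedean parameters are irreducible, so $\pi=\pi_1\boxplus\pi_2$, where each $\pi_i$ comes from a holomorphic cuspidal newform of even weight. By Shimura's theorem \cite[Th.~1]{Sh2}, each $\pi_i$ satisfies \eqref{equiv} over its Hecke field. We apply Theorem \ref{thmgeneral} with $d=2$ to $\pi_1$ and $\pi_2$.

From now on $\pi$ is cuspidal, and we check that it is arithmetic and sparse.

\subsubsection*{Arithmeticity}
In case (1), the twist is $L(s,E/K\otimes\xi\cdot(\chi\circ\mathrm N_{K/\Qq}))$. Critical values of a cohomological cusp form on $\GL_2$ over a number field, twisted by characters of finite order, are $\mathrm{Aut}(\Cc)$-equivariant after division by non-zero periods and Gauss sums \cite[Th.~8.1]{Hida}. This gives \eqref{equiv} with $k=\Qq(\xi)$.

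In case (2), let $f_3$ be the newform attached to $f_2\otimes\chi$. Let $D(s)=\sum a_nb_nn^{-s}$, where $a_n$ and $b_n$ are the classical Fourier coefficients of $f_1$ and $f_3$. By \cite[Th.~3]{Sh1}, the value $D(u)$, divided by a non-zero period depending only on $f_1$, is $\mathrm{Aut}(\Cc)$-equivariant for integers $u$ with $(k_1+k_2-2)/2<u<k_1$. This range contains the centre $u=(k_1+k_2-1)/2$.

The value of $D$ at the centre differs from $L(\demi,\pi\otimes\chi)$ by the value at $1$ of the $L$-function of an odd Dirichlet character, and by finitely many Euler factors. The former is finite and non-zero, and so are the latter, by temperedness. Thus \eqref{equiv} holds over the compositum of the Hecke fields of $f_1$ and $f_2$.

In case (3), $\pi$ is cohomological and has a Shalika model, and $\demi$ is a critical point. The equivariance of its twisted critical values, up to non-zero periods and Gauss sums, is \cite[Th.~7.1.2]{GR}. This gives \eqref{equiv} over the Hecke field of $f_1$.

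\subsubsection*{Sparsity}
We have
\[
2|\lambda(\ell)|=1+|\lambda(\ell)|^2-(1-|\lambda(\ell)|)^2 .
\]
By \eqref{RS}, $\pi$ is therefore sparse as soon as $|\lambda(\ell)|$ is bounded away from $1$ on a set of primes of positive lower density.

In case (1), $\lambda(\ell)=0$ for every prime $\ell$ inert in $K$.

In cases (2) and (3), the normalized eigenvalues of $f_1$ satisfy $|\lambda_{f_1}(\ell)|\leq1/8$ on a set of positive density. This follows from the Sato--Tate theorem \cite{BLGHT} if $f_1$ has no complex multiplication. Otherwise the eigenvalues vanish at almost all the inert primes. At the unramified primes of this set, $\lambda(\ell)$ is
\[
\lambda_{f_1}(\ell)\lambda_{f_2}(\ell)\qquad\text{or}\qquad\lambda_{f_1}(\ell)^3-2\lambda_{f_1}(\ell),
\]
and has modulus at most $1/2$.

Theorem \ref{thmgeneral} now applies to $\pi$. \qed

\subsection{Proof of Corollary \ref{cor}}
The $L$-function in (1) is the product of the functions $L(s,E/K\otimes\xi\cdot(\chi\circ\mathrm N_{K/\Qq}))$ over the characters $\xi$ of $\mathrm{Gal}(H/K)$. By Theorem \ref{thmmain}(1), each factor vanishes at the centre for a set of $\chi$ of density zero.

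In (2), $E$ corresponds to a newform of weight $2$, and $\varrho$ to a newform of weight $1$ \cite{KW}. By Theorem \ref{thmmain}(2), $L(s,E\otimes\varrho\otimes\chi)$ is non-zero at the centre for $100\%$ of the characters. Those unramified at the bad primes of $E$ have positive density, so the same is true among them. For such $\chi$, the representation $\varrho\otimes\chi$ is odd, irreducible and of conductor coprime to that of $E$. Under these conditions, Bertolini, Darmon and Rotger \cite[Th.~A]{BDR} proved that non-vanishing of the central value implies $(E(\ov\Qq)\otimes\varrho\otimes\chi)^{\mathrm{Gal}(\ov\Qq/\Qq)}=0$. \qed

\end{document}
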